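\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\e{\varepsilon}
\def\l{\lambda}
\def\L{\Lambda}
\def\n{\nabla}
\def\p{\partial}
\def\w{\omega}
\def\F{\mathcal F}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Free boundary for the two-phase problem with logarithm]{Optimal regularity of the free boundary for a two-phase obstacle-like problem with logarithmic singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the problem
\[
\Delta u=\l_+(-\log u^+)1_{\{u>0\}}-\l_-(-\log u^-)1_{\{u<0\}}\qquad\text{in }B_1\subset\R^n,
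\]
with $\l_\pm>0$. We prove that, in every dimension, both free boundaries are $C^1$ graphs near every point where the phases meet. Their normals have modulus of continuity $1/|\log r|$, and this is sharp. Neither flatness nor minimality is assumed.

The difficulty is that the linearized equation has a singular potential of the wrong sign, so the usual proof of directional monotonicity fails. Our replacement needs no homogeneity. It also covers the two-phase Alt--Phillips problem with exponent slightly below $1$.
\end{abstract}

\maketitle

\section{Introduction and Main results}

In \cite{KS}, Kriventsov and Shahgholian study the equation
\begin{equation}\label{eq:log}
\Delta u=-\l_+(\log u^+)1_{\{u>0\}}+\l_-(\log u^-)1_{\{u<0\}}\qquad\text{in }B_1\subset\R^n,
\end{equation}
where $\l_\pm>0$ and $u^\pm=\max(\pm u,0)$. They show that minimizers of the associated energy
\[
E(u)=\int\tfrac12|\n u|^2+(\l_+u^++\l_-u^-)(1-\log|u|)
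\]
have log-Lipschitz gradient, and they leave open the regularity of the free boundary $\Gamma=\p\{u>0\}\cup\p\{u<0\}$.

The one-phase problem, introduced in \cite{QS}, has since been studied in detail. Flat free boundaries of minimizers are smooth (Allen, Kriventsov and Shahgholian \cite{AKS}; see also Du and Zhou \cite{DZ}), and singular points are treated by Du, Tang and Zhou \cite{DTZ}. These works do not address the \emph{two-phase points} $\p\{u>0\}\cap\p\{u<0\}$. The hard ones are the \emph{branch points}, at which also $\n u=0$. We know of no regularity result for $\Gamma$ near such points, even in the plane.

The model is the two-phase obstacle problem $\Delta u=\l_+1_{\{u>0\}}-\l_-1_{\{u<0\}}$. Shahgholian, Uraltseva and Weiss \cite{SUW2} proved that its free boundary consists of two $C^1$ graphs near a branch point, and that these need not be $C^{1,\mathrm{Dini}}$. Their proof applies the maximum principle to $C\p_eu-|u|$. For \eqref{eq:log}, a derivative $v=\p_eu$ solves $\Delta v=-\l_\pm v/|u|$ in the two phases. This potential has the wrong sign, and it is not even integrable across the part of $\{u=0\}$ where $\n u\ne0$. Closeness to the model problem is not enough either: for H\"older coefficients, a stability argument gives Reifenberg vanishing sets rather than graphs \cite{ELS}.

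Our main result settles the question. By a \emph{solution} we mean a function $u\in C^1$ which satisfies the equation in the open set $\{u\neq0\}$. Minimizers are solutions \cite[Section 2]{KS}. We write $x=(x',x_n)$, $B_r'$ for balls in $\R^{n-1}$, and $\nu=\n u/|\n u|$ on $\{\n u\ne0\}$.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and let $u$ be a solution of \eqref{eq:log} with $|u|\le M$. There are $r_0\in(0,\frac18)$ and $C$, depending only on $n,\l_\pm,M$, with the following property. If $u$ takes both signs in $B_{r_0}$, then after a rotation there are $C^1$ functions $g_-\le g_+$ on $B'_{2r_0}$ such that, within $B_{2r_0}$,
\[
\{u>0\}=\{x_n>g_+(x')\},\qquad \{u<0\}=\{x_n<g_-(x')\},
\]
and
\[
|\n g_\pm(x')-\n g_\pm(y')|\le \frac{C}{|\log|x'-y'||}.
\]
Moreover, $\n u\neq0$ in $B_{2r_0}\cap\{u\ne0\}$, and
\begin{equation}\label{eq:osc}
\osc_{B_r(x_0)}\nu\le \frac{C}{|\log r|}\qquad\text{for } x_0\in\Gamma\cap B_{2r_0},\ r\le r_0 .
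\end{equation}
\end{theorem}

In particular, every two-phase point is regular, and one-phase singular points stay a definite distance away from the two-phase points. The modulus cannot be improved.

\begin{theorem}\label{thm:sharp}
Let $n\ge2$ and $\l_\pm=1$. There is a minimizer of $E$ on a ball about the origin which has a branch point at $0$, with $g_+(0)=|\n g_+(0)|=0$ and
\[
\limsup_{x'\to0}\frac{g_+(x')\,|\log|x'||}{|x'|}>0 .
\]
\end{theorem}

We prove Theorem \ref{thm:main} for a class of equations $\Delta u=f(u)$. Let $f(0)=0$ and $f(\pm t)=\pm f_\pm(t)$ for $t>0$, where $f_\pm$ are locally Lipschitz on $(0,\infty)$. We assume that, for some $t_0>0$,
\begin{equation}\label{eq:H}
f_\pm>0,\qquad -\delta f_\pm(t)\le tf_\pm'(t)\le0,\qquad \L^{-1}\le f_+/f_-\le\L\qquad\text{a.e. on }(0,t_0).
\end{equation}

\begin{theorem}\label{thm:general}
For $n\ge2$ and $\L\ge1$ there is a $\delta=\delta(n,\L)>0$ such that, if $f$ satisfies \eqref{eq:H}, then Theorem \ref{thm:main} holds for solutions of $\Delta u=f(u)$, with $r_0$ and $C$ depending only on $n,f,M$.
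\end{theorem}

Theorem \ref{thm:main} is the case $f_\pm=-\l_\pm\log t$, $t_0=e^{-1/\delta}$. Other examples are all positive powers of $|\log t|$, and the Alt--Phillips nonlinearities $f_\pm=\l_\pm t^{\gamma-1}$ with $1-\delta\le\gamma\le1$. For $0<\gamma<1$, Lindgren and Petrosyan \cite{LP} proved $C^1$ regularity for minimizers in the plane. In higher dimensions we know only of measure estimates \cite{AU}, apart from the endpoints $\gamma=1$ \cite{SUW2} and $\gamma=0$ \cite{DSV}. Our $\delta$ comes from compactness, and we do not reach the whole range $0<\gamma<1$.

The proof has two main ingredients. The first is a maximum principle for directional derivatives, with a barrier made of powers of $|\n u|$. It plays the role of the boundary Harnack principle \cite{AC,DS}. The second is a dichotomy. If the normals of the two phases differ by $\w$, then the phases must press against each other somewhere. There the Harnack inequality passes from one phase to the other with a loss of $\w$. This improves $\w$ to $\w-c\w^2$, which gives the logarithmic modulus. A logarithmic modulus also arises, by a different method, in the triple membrane problem \cite{SY}.

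The paper is organized as follows. Section \ref{sec:prelim} contains the basic estimates. Section \ref{sec:flat} shows that near a branch point the solution is almost one-dimensional at all points and scales. Section \ref{sec:mono} proves the maximum principle, Section \ref{sec:reg} proves Theorem \ref{thm:general}, and Section \ref{sec:sharp} proves Theorem \ref{thm:sharp}.

\section{Preliminary Analysis}\label{sec:prelim}

\subsection{Definitions and Notation}

Fix $n$ and $\L$. Unless stated otherwise, constants depend only on these. Let $\F_\delta$ be the class of $f$ satisfying \eqref{eq:H} with $t_0=\infty$, where always $\delta\le\frac1{8n}$. Put $F(t)=\int_0^tf$.

For $f\in\F_\delta$ the function $t/f_+(t)$ increases from $0$ to $\infty$, so we may define $m(r)$ by $m(r)=r^2f_+(m(r))$. From \eqref{eq:H},
\begin{equation}\label{eq:m}
R^{3/2}\le R^{2/(1+\delta)}\le \frac{m(Rr)}{m(r)}\le R^2\qquad\text{for }R\ge1 .
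\end{equation}
We call $f$ \emph{normalized} if $f_+(1)=1$, that is, $m(1)=1$. The rescaling
\[
u_{x,r}(z)=\frac{u(x+rz)}{m(r)}
\]
is a solution with the normalized nonlinearity $f(m(r)t)/f_+(m(r))\in\F_\delta$. More generally, if $S\ge m(r)$, then $u(x+rz)/S$ is a solution with a nonlinearity $\tilde f\in\F_\delta$ satisfying
\begin{equation}\label{eq:S}
\tilde f_+(1)=r^2f_+(S)/S\le m(r)/S\le1 .
\end{equation}
The natural length scale at a point is
\[
\ell(x)=\inf\{r>0:\ |u(x)|\le m(r),\ |\n u(x)|\le m(r)/r\}.
\]
It scales like a length, and it vanishes exactly where $u=|\n u|=0$. If $\ell=\ell(x)>0$, then $\max(|u_{x,\ell}(0)|,|\n u_{x,\ell}(0)|)=1$. Finally, set
\[
U_\l(x)=\tfrac12(x_n^+)^2-\tfrac\l2(x_n^-)^2,\qquad \l\in[\L^{-1},\L].
\]

\subsection{Basic Regularity of Solutions}

For $f\in\F_\delta$ the functions $u^\pm$ are subharmonic, and the usual nondegeneracy argument applies.

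\begin{lemma}\label{lem:nondeg}
Let $f\in\F_\delta$, let $u$ be a solution in $B_r(x)$, and let $x\in\overline{\{\pm u>0\}}$. Then $\sup_{B_r(x)}u^\pm\ge c_0m(r)$, where $c_0=1/(2n\L)$.
\end{lemma}

\begin{proof}
Let $S$ be the supremum, and assume $S\le m(r)$. On $\{u^\pm>0\}$ we have $\Delta u^\pm\ge f_+(m(r))/\L=m(r)/(\L r^2)$. Apply the maximum principle there to $u^\pm-c_0m(r)|\cdot-y|^2/r^2$, where $u^\pm(y)>0$, and let $y\to x$.
\end{proof}

The next lemma is a local version of Modica's argument \cite{Mo}.

\begin{lemma}\label{lem:grad}
Let $f\in L^{4n}_{\rm loc}(\R)$ be locally Lipschitz away from $0$, with $\int_{-1}^1|f|\le A$. If $u$ is a solution in $B_1$ and $|u|\le1$, then $|\n u|\le C(n,A)$ in $B_{1/2}$.
\end{lemma}

\begin{proof}
We work in the open set $\{\n u\ne0\}$. Using $u$ as a coordinate shows that $f(u)\in L^{4n}_{\rm loc}$ there. The equation holds there in distributions, since the fluxes through $\{u=\pm t\}$ cancel as $t\to0$. Hence $u\in W^{2,4n}_{\rm loc}$.

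Let $P=|\n u|^2-2F(u)$. Then $\n P=2(D^2u\n u-\Delta u\n u)$, and so $\Delta P=2|D^2u|^2-2f(u)^2$ in distributions. Thus $P\in W^{2,2n}_{\rm loc}\subset C^1$. Since $|D^2u|\ge|D^2u\,\nu|=|f(u)\nu+\n P/(2|\n u|)|$, we get
\[
LP:=\Delta P-\frac{2f(u)\n u\cdot\n P}{|\n u|^2}\ge\frac{|\n P|^2}{2|\n u|^2}.
\]
Let $\Phi''=1+|f|$ with $\Phi(0)=\Phi'(0)=0$, and let $\zeta\in C_c^\infty(B_{3/4})$ equal $1$ on $B_{1/2}$. Where $|\n u|^2>2(1+A)$ we have $|P|\le2|\n u|^2$, and
\begin{align*}
L\Phi(u)&=(1+|f(u)|)|\n u|^2-f(u)\Phi'(u)\ge\tfrac12(1+|f(u)|)|\n u|^2,\\
L(\zeta^2P)&=\zeta^2LP+4\zeta\n\zeta\cdot\n P+PL(\zeta^2)\ge-C(1+|f(u)|)|\n u|^2 .
\end{align*}
So for a large $K$ the function $W=\zeta^2P+K\Phi(u)$ satisfies $LW\ge1+|f(u)|$ on this set. Near a critical point of $W$ the drift term is $o(1)|f(u)|$, so $W$ is strictly subharmonic there. Therefore the maximum of $W$ on $\overline{B_{3/4}}$ is attained where $\zeta=0$ or $|\n u|^2\le2(1+A)$. At such points $W\le C(n,A)$.
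\end{proof}

For $f\in\F_\delta$, this and \eqref{eq:S} give
\begin{equation}\label{eq:grad}
\sup_{B_{r/2}(x)}|\n u|\le \frac Cr\Big(\sup_{B_r(x)}|u|+m(r)\Big).
\end{equation}
We use \eqref{eq:grad} to show that the set where $u$ is small is mean porous, in the sense of \cite{KR}.

\begin{lemma}\label{lem:Lp}
There is a $\delta_0>0$ such that the following holds. Let $f\in\F_{\delta_0}$ with $f_+(1)=\e\le1$, and let $u$ be a solution in $B_2$ with $|u|\le1$. Then $\|f(u)\|_{L^{2n}(B_1)}\le C\e^{3/4}$, and $\Delta u=f(u)$ in distributions on $B_1$.
\end{lemma}

\begin{proof}
Note that $m(r)\ge\e r^2$ for $r\le1$. Let $J_0$ be the least integer with $2^{-J_0}\le c_0\e$. For $J\ge J_0$ put $E_J=\{x\in B_1:0<|u|<2^{-3J-1}\}$.

Fix $x\in E_J$ and let $S_j=\sup_{B_{2^{-j}}(x)}|u|$. Then $S_0\le1$, and Lemma \ref{lem:nondeg} gives $S_j\ge c_0m(2^{-j})$ and $S_J\ge2^{-3J}$. Hence $S_j\le64S_{j+1}$ for at least $J/2$ indices $0\le j<J$. For each such $j$, apply \eqref{eq:grad} around a point of $\overline{B_{2^{-j-1}}(x)}$ where $|u|=S_{j+1}$. This gives a ball of radius $c2^{-j}$ inside $B_{2^{-j}}(x)$ on which $|u|\ge S_{j+1}/2$. That ball misses $E_J$.

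There are $3^n$ shifted dyadic systems such that each ball of radius $2^{-j}$ lies in a cube of side $2^{3-j}$ from one of them. Call a cube of side at most $8$ \emph{porous} if one of its descendants $N$ generations down misses $E_J$. If $N=N(n,\L)$ is large, every $x\in E_J$ lies in at least $J/(2\cdot3^nN)$ porous cubes from a single system whose generations agree modulo $N$.

Fix the system and the residue. Let $A_i$ be the union of those porous cubes which meet $E_J$ and have exactly $i$ porous ancestors with this residue. Each cube of $A_{i+1}$ lies in a cube of $A_i$ and avoids its empty descendant, so $|A_{i+1}|\le(1-2^{-nN})|A_i|$. It follows that $|E_J|\le C2^{-\beta J}$, where $\beta>0$ does not depend on $\delta_0$. Take $\delta_0=\min(\beta,1)/(12n)$. As $|f(u)|\le\L\e|u|^{-\delta_0}$,
\[
\int_{B_1}|f(u)|^{2n}\le C\e^{2n}\Big(2^{6n\delta_0J_0}+\sum_{J\ge J_0}2^{(6n\delta_0-\beta)J}\Big)\le C\e^{2n(1-3\delta_0)}\le C\e^{3n/2}.
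\]

It remains to remove the set $Z=\{u=|\n u|=0\}$, off which the equation is already known. In a ball $B\subset B_1$ solve $\Delta\psi=f(u)-\mu$, with $\mu>0$ and $\psi=u$ on $\p B$. Then $\psi\in W^{2,2n}_{\rm loc}$. Suppose that $\max(u-\psi)>0$. For $|p|\le p_0$ small, the maximum points of $u-\psi+p\cdot x$ are interior. They lie in $Z$, because this function is strictly subharmonic elsewhere, and so $\n\psi=p$ at them.

Let $A$ be the set of all these points. The map $\n\psi\in W^{1,2n}_{\rm loc}$ sends null sets to null sets, and $\n\psi(A)$ is a ball, so $|A|>0$. Take a density point $x$ of $A$ at which $\n\psi$ is differentiable and $\Delta\psi=-\mu$. Since $u=0$ on $A$, the restriction of $\psi(y)-\n\psi(x)\cdot y$ to $A$ has its minimum at $x$. Hence $D^2\psi(x)\ge0$, a contradiction. So $u\le\psi$. Arguing in the same way from below and letting $\mu\to0$ finishes the proof.
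\end{proof}

From now on $\delta\le\delta_0$. The following is a direct consequence of Lemmas \ref{lem:nondeg} and \ref{lem:Lp}.

\begin{lemma}\label{lem:compact}
Let $u_k$ be locally uniformly bounded solutions with nonlinearities $f_k\in\F_{\delta_k}$, where $f_{k,+}(1)$ is bounded. Then $u_k$ is bounded in $W^{2,2n}_{\rm loc}\subset C^{1,1/2}_{\rm loc}$, so a subsequence converges in $C^1_{\rm loc}$ to some $U$.

If $f_k=f$ is fixed, then $U$ is a solution for $f$. If the $f_k$ are normalized and $\delta_k\to0$, then $m_k(r)\to r^2$ and, along a subsequence with $f_{k,-}(1)\to\l$,
\begin{equation}\label{eq:model}
\Delta U=1_{\{U>0\}}-\l1_{\{U<0\}} .
\end{equation}
In both cases, interior limits of points of $\overline{\{\pm u_k>0\}}$ belong to $\overline{\{\pm U>0\}}$.
\end{lemma}

As in \cite{AKS}, we work with ratios of derivatives. Their equation remains valid across $\{u=0\}$.

\begin{lemma}\label{lem:ratio}
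Let $u$ be a solution, $f\in\F_\delta$, and $e,\xi\in\R^n$. On $\{\p_eu>0\}$, the function $\sigma=\p_\xi u/\p_eu$ is a weak solution of $\dv((\p_eu)^2\n\sigma)=0$.
\end{lemma}

\begin{proof}
For a test function $\zeta$, approximation of $u$ in $W^{2,2}$ gives the first equality in
\[
\int(u_e\n u_\xi-u_\xi\n u_e)\cdot\n\zeta=\int\Delta u\,(u_e\zeta_\xi-u_\xi\zeta_e)=\int\p_eF(u)\,\zeta_\xi-\p_\xi F(u)\,\zeta_e=0.\qedhere
\]
\end{proof}

So $\sigma$ satisfies the Harnack inequality and De Giorgi's estimate wherever $\p_eu$ is comparable to a constant.

\subsection{The Model Problem}

\begin{proposition}\label{prop:model}
Let $U$ solve \eqref{eq:model} in $\R^n$, with $|U|\le C(1+|x|^2)$.
\begin{enumerate}
\item[(a)] If $0$ is a branch point, then $U=U_\l$ after a rotation.
\item[(b)] If $\liminf_{r\to\infty}r^{-2}\sup_{x\in B_r}|U(x)-U(-x)|>0$, then $U(x)=\varphi(x\cdot e)$ with $|e|=1$ and $\varphi$ nondecreasing.
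\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) is the classification of \cite{SUW1}. Part (b) follows from standard facts in \cite[Chapters 2 and 3]{PSU}. By Weiss's monotonicity formula, $U^r=U(r\cdot)/r^2$ converges in $C^1_{\rm loc}$, along some sequence $r\to\infty$, to a $2$-homogeneous solution. Any such solution is either an even polynomial or a monotone function of one variable. The hypothesis excludes the first case.

For every $\xi$, the functions $(\p_\xi U)^\pm$ are subharmonic. Their Alt--Caffarelli--Friedman functional is nondecreasing in $r$, and it is bounded by $C\prod_\pm\|(\p_\xi U^r)^\pm\|^2_{L^2(B_2)}$, which tends to $0$ along the sequence. So no derivative $\p_\xi U$ changes sign. All nonzero values of $\n U$ are therefore positive multiples of one vector.
\end{proof}

A \emph{profile} is a nondecreasing solution $\varphi$ of \eqref{eq:model} on $\R$ with $0\in\supp\varphi$. A profile has a zero, since otherwise it would be a parabola. Hence
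\begin{equation}\label{eq:ode}
(\varphi')^2=2\varphi^++2\l\varphi^-+P\qquad\text{for a constant }P\ge0 .
\end{equation}
If $|\varphi(0)|\le1$ and $\varphi'(0)\le1$, integrating the equation gives
\begin{equation}\label{eq:prof1}
\max_{[-1,1]}|\varphi|\le2+\tfrac\L2,\qquad\varphi(1)-\varphi(-1)\ge\tfrac1{2\L}.
\end{equation}
Also, by \eqref{eq:ode},
\begin{equation}\label{eq:prof2}
\max(|\varphi(0)|,\varphi'(0))=1\quad\Longrightarrow\quad\varphi'(0)\ge1/\L .
\end{equation}

\section{Flatness at All Scales}\label{sec:flat}

We first find one scale at which $u$ is almost one-dimensional. As in \cite{ASUW,KS}, the point is to exclude harmonic quadratic polynomials as limits. We do this by a choice of scale, without a monotonicity formula.

\begin{proposition}\label{prop:flat}
For every $\eta>0$ there is a $\delta>0$ such that the following holds. If $f\in\F_\delta$ and $0$ is a branch point of a solution $u$, then there are arbitrarily small $r$ for which $\|u_{0,r}-U_\l\|_{C^1(B_4)}<\eta$, for some $\l$ and after some rotation.
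\end{proposition}

\begin{proof}
Otherwise there are $\delta_k\to0$, $f_k$, $u_k$ and $\rho_k>0$ such that the conclusion fails for all $r\le\rho_k$. We drop the index $k$ where possible. Set
\[
H_u(r)=r^{-2}\Big(\fint_{\p B_r}u^2\Big)^{1/2},\qquad\theta=\frac1kf_+\Big(\sup_{B_{\rho}}|u|\Big).
\]
The function $H_u(r)-\theta\log r$ tends to $\infty$ as $r\to0$. So there is an $r\le\rho/k$ at which it attains its maximum over $[r,\rho]$.

Let $S=r^2H_u(r)$ and $v=u(r\cdot)/S$. Since $|u|$ is subharmonic, Lemma \ref{lem:nondeg} gives $S\ge cm(r)$. The nonlinearity $\tilde f$ of $v$ therefore satisfies
\[
\e:=\tilde f_+(1)=f_+(S)/H_u(r)\le C .
\]
Also $\theta\le f_+(S)/k$, because $f_+$ is nonincreasing. By the choice of $r$,
\begin{equation}\label{eq:record}
H_v(1)=1,\qquad H_v'(1)\le\frac\e k,\qquad H_v(R)\le1+\frac\e k\log R\quad\text{for }1\le R\le k.
\end{equation}
Thus a subsequence of the $v$ converges in $C^1_{\rm loc}(\R^n)$ to a function which has at most quadratic growth and is not identically zero in $B_1$.

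If $\e\not\to0$, then along a subsequence $S/m(r)$ is bounded, by \eqref{eq:S}. Then $u_{0,r}$ converges to a solution of \eqref{eq:model} with quadratic growth and a branch point at $0$. This contradicts Proposition \ref{prop:model}(a).

If $\e\to0$, let $h$ be the harmonic function in $B_1$ with $h=v$ on $\p B_1$. Lemma \ref{lem:Lp} gives $\|v-h\|_{C^1(B_1)}\le C\e^{3/4}$, so $|h(0)|+|\n h(0)|\le C\e^{3/4}$. Expanding in spherical harmonics,
\[
\int_{B_1}|\n v|^2-2\int_{\p B_1}v^2\ge\int_{B_1}|\n h|^2-2\int_{\p B_1}h^2\ge-C\e^{3/2}.
\]
On the other hand, $t\tilde f(t)\ge\e\min(|t|,1)/\L$. Therefore
\[
|\p B_1|\,H_v'(1)=\int_{B_1}\big(|\n v|^2+v\tilde f(v)\big)-2\int_{\p B_1}v^2\ge c\e-C\e^{3/2},
\]
which contradicts \eqref{eq:record} for large $k$.
\end{proof}

We now propagate this information. Call a pair $(x,r)$ \emph{good} if
\[
\sup_{B_1}|u_{x,r}|\le3+\L\qquad\text{and}\qquad\sup_{z\in B_1}|u_{x,r}(z)-u_{x,r}(-z)|\ge\frac1{4\L}.
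\]
If $(x,r)$ is good, then $u_{x,r}$ is bounded in $C^{1,1/2}(B_{7/8})$. A solution $u$ in $B_2$ with normalized $f\in\F_\delta$ is \emph{admissible} if, for all $x\in B_1\cap\supp u$:
\begin{enumerate}
\item[(A1)] $(x,r)$ is good for every $r\in(0,1]$ with $r\ge\ell(x)$;
\item[(A2)] $|\n u(x)|\ge \dfrac{m(\ell(x))}{2\L\ell(x)}$ whenever $\ell(x)>0$.
\end{enumerate}
This notion is invariant under rotations. If $u$ is admissible and $B_r(x)\subset B_1$, then $u_{x,r}$ is admissible. Since $m(r)\ge r^2$ for $r\le1$, and $m(r)\ge r$ for $r\ge1$, (A2) implies
\begin{equation}\label{eq:lower}
2\L|\n u|\ge\min(\ell,1)\quad\text{and}\quad2\L|\n u|\ge\min(|u|^{1/2},1)\qquad\text{in }B_1.
\end{equation}

\begin{lemma}\label{lem:blowup}
Let $u_k$ be solutions with $f_k\in\F_{\delta_k}$, where $\delta_k\to0$. Let $x_k\in\supp u_k$ and $r_k\searrow0$, with $\ell(x_k)\le r_k$. Suppose that $(x_k,r)$ is good for $2r_k\le r\le1$. Then a subsequence of $(u_k)_{x_k,r_k}$ converges in $C^1_{\rm loc}(\R^n)$ to $\varphi(z\cdot e)$, where $\varphi$ is a profile with $|\varphi(0)|\le1$ and $\varphi'(0)\le1$.
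\end{lemma}

\begin{proof}
By \eqref{eq:m} and Lemma \ref{lem:compact}, a subsequence converges to a solution $U$ of \eqref{eq:model} with $0\in\supp U$. For all $R\ge2$ we have $\sup_{B_R}|U|\le(3+\L)R^2$ and $\sup_{B_R}|U(z)-U(-z)|\ge R^2/(4\L)$. Apply Proposition \ref{prop:model}(b).
\end{proof}

\begin{proposition}\label{prop:adm}
There are $\eta,\delta>0$ such that, if $f\in\F_\delta$ is normalized and $u$ is a solution with $\|u-U_\l\|_{C^1(B_4)}\le\eta$, then $u$ is admissible.
\end{proposition}

\begin{proof}
Consider a sequence $u_k$ with $\eta_k,\delta_k\to0$. If (A1) fails at $x_k$, choose a radius $r_k$ for which it fails and which exceeds half the supremum of all such radii. Along a subsequence, $(u_k)_{x_k,r_k}$ converges uniformly on $B_1$ to $\varphi(z\cdot e)$, where $\varphi$ is a profile satisfying \eqref{eq:prof1}. When $r_k\to0$ this is Lemma \ref{lem:blowup}, and otherwise it follows from $u_k\to U_\l$. But then $(x_k,r_k)$ is good for large $k$, a contradiction.

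If (A2) fails at $x_k$, argue in the same way with $r_k=\ell(x_k)$, using (A1) and \eqref{eq:prof2}.
\end{proof}

\section{Directional Monotonicity}\label{sec:mono}

The following maximum principle allows us to ignore the region where the gradient is small. It rests on the fact that, at a profile, $|\n u|^{3/2}$ and $-|\n u|^{1/2}$ are both strict subsolutions of the linearized equation.

\begin{lemma}\label{lem:key}
There are $\delta,\tau_0\in(0,1)$ such that the following holds. Let $u$ be admissible, $0<\tau\le\tau_0$ and $\xi\in\R^n$. Suppose that
\[
\xi\cdot\nu\ge-\tau^{-1/4}\ \text{ in }B_1\cap\{\n u\ne0\},\qquad\xi\cdot\nu\ge1\ \text{ in }B_1\cap\{|\n u|\ge\tau\}.
\]
Then $\p_\xi u\ge0$ in $B_{1/2}$.
\end{lemma}

\begin{proof}
Suppose not. Then there are counterexamples $u_k,\xi_k$ with $\delta_k,\tau_k\to0$, and points $y_k\in B_{1/2}$ where $\p_{\xi_k}u_k<0$. On $B_1\cap\{|\n u_k|\le1\}$ consider the continuous function
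\[
Z_k=|\n u_k|^{1/2}\,\xi_k\cdot\nu-|\n u_k|+|x-y_k|^2,
\]
where the first term is $0$ if $\n u_k=0$. We have $Z_k(y_k)<0$. Also $Z_k\ge0$ where $\n u_k=0$, and where $\tau_k\le|\n u_k|\le1$. If $|\n u_k|\le\tau_k$ and $|x-y_k|\ge\frac14$, then $Z_k\ge\frac1{16}-\tau_k^{1/4}-\tau_k>0$. So $Z_k$ has a negative minimum at a point $x_k\in B_{3/4}$ with $0<p_k:=|\n u_k(x_k)|<\tau_k$.

By \eqref{eq:lower}, $\ell_k:=\ell(x_k)\le2\L p_k\to0$. By Lemma \ref{lem:blowup} and \eqref{eq:prof2}, we may assume $(u_k)_{x_k,\ell_k}\to\varphi(z\cdot e)$ with $\varphi'(0)>0$. Fix a ball $B=B_\rho$ on whose closure $a(z):=\varphi'(z\cdot e)/\varphi'(0)$ is positive. Write $x=x_k+\ell_kz$ for $z\in B$. Both $a_k(z):=|\n u_k(x)|/p_k$ and $\p_eu_k(x)/p_k$ converge uniformly to $a$. In particular $|\n u_k(x)|\le1$, so $Z_k(x)\ge Z_k(x_k)$.

Set $b_k=|x_k-y_k|^2-Z_k(x_k)>0$. Since $\ell_k\le2\L p_k$,
\[
\big||x-y_k|^2-|x_k-y_k|^2\big|\le C(\ell_kb_k^{1/2}+\ell_k^2)\le C\ell_k^{1/2}(p_k+b_k).
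\]
Put
\[
\alpha_k=\frac{p_k}{p_k+b_k},\qquad V_k(z)=\frac{\p_{\xi_k}u_k(x)}{p_k^{1/2}(p_k+b_k)} .
\]
The inequality $Z_k(x)\ge Z_k(x_k)$ now gives
\[
V_k\ge\alpha_ka_k^{3/2}-(1-\alpha_k)a_k^{1/2}-o(1)\ \text{ in }B,\qquad V_k(0)=2\alpha_k-1 .
\]
The functions $\sigma_k=p_kV_k/\p_eu_k(x)$ are thus bounded below in $B$ and bounded at $0$. By Lemma \ref{lem:ratio} they solve uniformly elliptic equations. The Harnack inequality and De Giorgi's estimate give a subsequence which converges locally uniformly, and weakly in $H^1_{\rm loc}$, to a function $\sigma$ with
\[
\dv(a^2\n\sigma)=0,\qquad\sigma\ge\alpha a^{1/2}-(1-\alpha)a^{-1/2},
\]
and with equality at $0$. Here $\alpha=\lim\alpha_k\in[0,1]$. Since $a$ is Lipschitz, $\sigma\in C^1$.

If $\varphi(0)=0$, then $\varphi'(y)=\varphi'(0)+y^++\l y^-$. The lower bound for $\sigma$ then has a convex corner at $0$, which is impossible for $\sigma\in C^1$.

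If $\varphi(0)\ne0$, then $a$ is affine and nonconstant near $0$, so $a\sigma$ is harmonic there. It is touched from below at $0$ by $\alpha a^{3/2}-(1-\alpha)a^{1/2}$, whose Laplacian at $0$ is $\frac14(1+2\alpha)|\n a|^2>0$. This is again a contradiction.
\end{proof}

\begin{proposition}\label{prop:lip}
Let $\delta$ be as small as in Proposition \ref{prop:adm} and Lemma \ref{lem:key}, and let $f\in\F_\delta$ be normalized. For every $\w\in(0,1)$ there is an $\eta>0$ such that, if $u$ is a solution with $\|u-U_\l\|_{C^1(B_4)}\le\eta$, then $|\n'u|\le\w\,\p_nu$ in $B_{1/2}$.
\end{proposition}

\begin{proof}
Let $\xi=2e_n+2\theta/\w$, where $\theta\perp e_n$ is a unit vector. Choose $\tau\le\tau_0$ with $\tau^{-1/4}\ge4/\w\ge|\xi|$. On $\{|\n u|\ge\tau\}$ we have $|\nu-e_n|\le2\eta/\tau$, so $\xi\cdot\nu\ge1$ there if $\eta$ is small. Apply Proposition \ref{prop:adm} and Lemma \ref{lem:key}.
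\end{proof}

\section{Regularity of the Free Boundary}\label{sec:reg}

\subsection{Improvement of Oscillation}

Fix $\kappa=1/200$. In this subsection $u$ is admissible, $0\in\Gamma$, $\ell(0)\le1$, and
\begin{equation}\label{eq:cone}
|\n'u|\le\w\,\p_nu\qquad\text{in }B_1 .
\end{equation}
Both $\delta$ and $\w>0$ are assumed smaller than constants depending on $n$ and $\L$. We also assume that one of the following holds:
\begin{enumerate}
\item[(I)] $u$ does not change sign in $B_1$;
\item[(II)] $u$ takes both signs in $B_{\kappa\w/2}$.
\end{enumerate}
By (A1), $\|u\|_{C^{1,1/2}(B_{7/8})}\le C$. By \eqref{eq:cone}, $u(x)\ge u(y)$ whenever $x,y\in B_1$ and $x_n-y_n\ge\w|x'-y'|$. By \eqref{eq:lower}, $\p_nu>0$ where $u\ne0$. Let $z_\pm=\pm e_n/2$. Ratios of derivatives are always considered on $\{\n u\ne0\}$.

\begin{lemma}\label{lem:bh}
If $\sigma=\p_\xi u/\p_nu\ge0$ in $B_1$, then $\sigma\ge c_1\min\sigma(z_\pm)$ in $B_{1/4}$. The minimum is over the signs which $u$ takes in $B_1$.
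\end{lemma}

\begin{proof}
For each of these signs, Lemma \ref{lem:nondeg} gives $\sup_{B_{1/4}}u^\pm\ge c$. By monotonicity, $\pm u\ge c$ on the disc $\{|x'|\le\frac12,\ x_n=\pm\frac12\}$.

Let $x\in B_{1/2}$ with $|\n u(x)|\ge\tau_0/2$, and suppose that $u(x)\ge0$. Join $x$ to $z_+$ by a vertical segment followed by a horizontal one. This path lies in $B_{3/4}$. Near $x$ we have $\p_nu\ge c$, by the $C^{1,1/2}$ bound. Hence $u\ge c$ on the rest of the path, and \eqref{eq:lower} gives $\p_nu\ge c$ there as well. The same bound, with a smaller $c$, holds in a neighborhood of the path of fixed size. The Harnack inequality gives $\sigma(x)\ge c\sigma(z_+)$. If $u(x)<0$, use $z_-$ instead.

Thus $\sigma\ge3s$ on $B_{1/2}\cap\{|\n u|\ge\tau_0/2\}$, where $s=c_1\min\sigma(z_\pm)$. We may assume $s>0$. The vector $\xi'=\xi/s-e_n$ satisfies $\xi'\cdot\nu=(\sigma/s-1)\nu_n$. This is at least $-1$ everywhere, and at least $1$ on the set above. Lemma \ref{lem:key}, applied to $u_{0,1/2}$ and $\xi'$ with $\tau=\tau_0$, gives $\sigma\ge s$ in $B_{1/4}$.
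\end{proof}

In case (II) we must compare the two phases. Let $t=m(\w)\ge\w^2$. By Lemma \ref{lem:nondeg}, \eqref{eq:m} and monotonicity, $\pm u>t$ on $B_1\cap\{\pm x_n\ge C\w\}$. So over $\overline{B'_{1/2}}$ the level sets $\{u=\pm t\}$ are $C^1$ graphs $x_n=h_\pm(x')$, with $|h_\pm|\le C\w$ and $|\n h_\pm|\le\w$. Define
\[
w=h_+-h_-,\qquad w_0=\sqrt2\,\w\Big(1+\sqrt{f_+(t)/f_-(t)}\Big).
\]
The number $w_0$ is the width one would see if the phases were just touching. The next lemma says that a smaller width forces them to communicate.

\begin{lemma}\label{lem:width}
In case (II), $w(0)\le w_0+3\kappa\w$. Moreover, there is a $c_2>0$ such that, if $|x'|\le\frac12$ and $w(x')\le w_0-\kappa\w$, then
\[
\sigma(x',h_-(x'))\ge c_2\,\sigma(x',h_+(x'))
\]
for every ratio $\sigma=\p_\xi u/\p_nu$ which is nonnegative in $B_1$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $\delta_k,\w_k\to0$ and $c_2=1/k$. Let $x_k$ be a point of $\Gamma$ on the vertical segment between the two graphs. For the first claim take $x_k=0$. After passing to a subsequence, there are two cases.

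\emph{Case 1: $\ell(x_k)/\w_k\to\infty$.} Put $\rho_k=\min(\ell(x_k),1)$. As $u_k(x_k)=0$, we have by \eqref{eq:m}
\[
|\n u_k(x_k)|\ge \frac{m(\rho_k)}{\rho_k}\ge\Big(\frac{\rho_k}{\w_k}\Big)^{1/2}\frac{t_k}{\w_k}.
\]
We use the $C^{1,1/2}$ bound for $(u_k)_{x_k,\rho_k}$ if $\ell(x_k)\le1$, and that for $u_k$ otherwise. It shows that $\p_nu_k=(1+o(1))|\n u_k(x_k)|$ on $B_{R\w_k}(x_k)$, for every fixed $R$. So the width is $o(\w_k)$, and the Harnack inequality holds along the segment with a uniform constant. Both claims therefore hold for large $k$.

\emph{Case 2: $\ell(x_k)\le K\w_k$.} Apply Lemma \ref{lem:blowup} with $r_k=K\w_k$. By \eqref{eq:cone}, we find that $(u_k)_{x_k,\w_k}\to\varphi(z_n)$, where $\varphi$ is a profile with $\varphi(0)=0$. Then $w_0/\w_k\to W_0:=\sqrt2(1+\l^{-1/2})$, and $w/\w_k\to W:=\varphi^{-1}(1)-\varphi^{-1}(-1)$. By \eqref{eq:ode}, either
\[
P>0\ \text{ and }\ W<W_0,\qquad\text{or}\qquad P=0\ \text{ and }\ W=W_0+|\{\varphi=0\}|.
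\]
For the first claim, (II) and monotonicity give $\pm u_k(\pm\kappa\w_ke_n)>0$. By Lemma \ref{lem:compact}, $\{\varphi=0\}\subset[-\kappa,\kappa]$, so $W\le W_0+2\kappa$. For the second claim, $W<W_0$ forces $\varphi'\ge\sqrt P>0$. The Harnack inequality then holds along the segment with a constant independent of $k$. In both situations we have a contradiction.
\end{proof}

\begin{proposition}\label{prop:decay}
Let $\mathbf s=\n'u/\p_nu$. If $\diam\mathbf s(B_1)\le\w$, then $\diam\mathbf s(B_{1/4})\le\w-c_3\w^2$.
\end{proposition}

\begin{proof}
Fix a unit vector $\theta\in\R^{n-1}$. Let $\sigma=\theta\cdot\mathbf s$, and let $a$ and $b$ be its infimum and supremum in $B_1$. It suffices to show that $\osc_{B_{1/4}}\sigma\le\w-c_3\w^2$, so we may assume $b-a>\w/2$. Lemma \ref{lem:bh} applies to both $\sigma-a$ and $b-\sigma$. In case (I), one of these is at least $\w/4$ at the relevant point $z_\pm$, and we are done.

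In case (II), we claim that for a small $\e=\e(n,\L)$ one of the two functions is at least $\e\w^2$ at both points $z_\pm$. By Lemma \ref{lem:bh}, this will finish the proof. If the claim is false, then after possibly replacing $\theta$ by $-\theta$,
\[
(b-\sigma)(z_+)<\e\w^2,\qquad(\sigma-a)(z_-)<\e\w^2 .
\]
The function $v=(b-\sigma)\p_nu\ge0$ is a directional derivative of $u$. So $\Delta v=f'(u)v\le0$ in $\{u\neq0\}$. By \eqref{eq:lower}, $\p_nu\ge c\w$ on the graph of $h_+$. Consider the Lipschitz domain $\{|x'|<\frac12,\ h_+(x')<x_n<\frac34\}$. As $v(z_+)\le C\e\w^2$, the part of the graph on which $b-\sigma\ge\sqrt\e\,\w$ has harmonic measure at most $C\sqrt\e$, seen from $z_+$.

By Dahlberg's theorem \cite{Da}, harmonic measure and surface measure in a Lipschitz domain are $A_\infty$-equivalent, with constants depending only on the Lipschitz character and the position of the pole. We argue in the same way below the graph of $h_-$. This gives a set $N\subset B'_{1/2}$, with $|N|\le C\e^c$, such that
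\[
\sigma(x',h_+(x'))>b-\sqrt\e\,\w,\qquad\sigma(x',h_-(x'))<a+\sqrt\e\,\w\qquad\text{for }x'\notin N.
\]
Take $\sqrt\e<\min(\frac18,\frac{c_2}4)$. Since $\p_\theta h_\pm=-\sigma$ on the graphs, and by Lemma \ref{lem:width} applied to $\sigma-a$,
\begin{equation}\label{eq:offN}
\p_\theta w\le-\w/4\quad\text{and}\quad w>w_0-\kappa\w\qquad\text{on }B'_{1/2}\setminus N.
\end{equation}
If $\e$ is small, Fubini's theorem gives a point $x'\in B'_\kappa$ such that $x'+\theta/4\notin N$ and $|\{s\in[0,\frac14]:x'+s\theta\in N\}|\le\kappa$. Using $|\n w|\le2\w$ and $w(0)\le w_0+3\kappa\w$, we get
\[
w(x'+\tfrac\theta4)\le w_0+5\kappa\w-\tfrac\w4(\tfrac14-\kappa)+2\kappa\w\le w_0+8\kappa\w-\tfrac\w{16}<w_0-\kappa\w .
\]
This contradicts \eqref{eq:offN}.
\end{proof}

\subsection{Proof of the Main Theorem}

\begin{proposition}\label{prop:epsreg}
There are $\eta,\delta>0$ such that the following holds. Let $f\in\F_\delta$ be normalized, and let $u$ be a solution with $\|u-U_\l\|_{C^1(B_4)}\le\eta$. Then the conclusions of Theorem \ref{thm:main} hold with $r_0=1/16$ and $C=C(n,\L)$.
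\end{proposition}

\begin{proof}
By Proposition \ref{prop:adm}, $u$ is admissible. Fix $x_0\in\Gamma\cap B_{1/4}$. For $\eta$ small, $\ell:=\ell(x_0)\le1$. Let $r_j=4^{-j-1}$, and let $O_j$ be the diameter of $\nu(B_{r_j}(x_0))$ in the sphere. By Proposition \ref{prop:lip} we may assume that $O_0\le\vartheta_0$, a small constant. Put
\[
D=\max\big(\dist(x_0,\{u>0\}),\dist(x_0,\{u<0\})\big).
\]

We claim that, if $O_j\le\vartheta\le\vartheta_0$, then $O_{j+1}\le\vartheta-c_4\vartheta^2$ in each of these situations:
\[
\text{(i) }\ \ell\le r_j\le D;\qquad\text{(ii) }\ \ell\le r_j\ \text{ and }\ D<\kappa\vartheta r_j/2;\qquad\text{(iii) }\ r_j\le c_5\ell .
\]
Rotate so that $e_n\in\nu(B_{r_j}(x_0))$. The map $\nu\mapsto\nu'/\nu_n$ expands distances on the spherical cap of radius $\vartheta$ by a factor between $1$ and $\cos^{-2}\vartheta$. So $u_{x_0,r_j}$ satisfies \eqref{eq:cone} and $\diam\mathbf s(B_1)\le\w$, with $\w=\vartheta/\cos^2\vartheta$.

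In situations (i) and (ii) we are in cases (I) and (II) respectively. Proposition \ref{prop:decay} gives $O_{j+1}\le\w-c_3\w^2\le\vartheta-c_4\vartheta^2$ if $\vartheta_0$ is small. In situation (iii), $|\n u_{x_0,\ell}(0)|=1$. By (A1), $\p_nu$ is then comparable to a constant on $B_{r_j}(x_0)$ if $c_5$ is small. The Harnack inequality, applied to each $\theta\cdot\mathbf s$, gives $O_{j+1}\le(1-c)\w$. This proves the claim.

Define $\vartheta_{j+1}=\vartheta_j-c_4\vartheta_j^2$ if one of (i)--(iii) holds with $\vartheta=\vartheta_j$, and $\vartheta_{j+1}=\vartheta_j$ otherwise. Then $O_j\le\vartheta_j$ for all $j$. At a step of the first kind, $1/\vartheta_j$ increases by an amount between $c_4$ and $2c_4$. In particular $1/\vartheta_j\le C(j+1)$. A step $i<j$ of the second kind must therefore satisfy
\[
c_5\ell<r_i<\ell\qquad\text{or}\qquad D<r_i\le C(j+1)D .
\]
There are at most $C\log(j+2)$ such steps. Hence $\vartheta_j\le C/(j+1)$, which is \eqref{eq:osc} for $x_0\in\Gamma\cap B_{1/4}$ and $r\le\frac14$.

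Return to the original coordinates. For $\eta$ small, $u$ is positive on the top and negative on the bottom of the cylinder $B'_{1/8}\times(-\frac18,\frac18)$. Also $|\n'u|\le\p_nu$, and $\p_nu>0$ where $u\ne0$. For small $t>0$, the sets $\{u=\pm t\}$ are therefore graphs with gradient $-\mathbf s$. As $t\searrow0$ they converge uniformly to $1$-Lipschitz graphs $g_\pm$ bounding the two phases. By \eqref{eq:osc}, on each ball of radius $r$ the functions $g_\pm$ differ from a linear function by one with Lipschitz constant $C/|\log r|$. So they are $C^1$, with the stated modulus.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Take $\eta$ from Proposition \ref{prop:epsreg}. Then take $\delta$ small enough for that proposition, and for Proposition \ref{prop:flat} with this $\eta$.

If the theorem fails for some $f$ and $M$, there are solutions $|u_k|\le M$ which take both signs in $B_{1/k}$ and violate the conclusion with $r_0=1/k$, $C=k$. By Lemma \ref{lem:grad} they are uniformly Lipschitz in $B_{1/2}$. So $|u_k|<t_0$ in a fixed ball $B_\rho$ for large $k$. After making $f_\pm$ constant on $[t_0,\infty)$, we may assume that $f\in\F_\delta$. By Lemma \ref{lem:compact}, a subsequence converges in $C^1_{\rm loc}(B_\rho)$ to a solution $u$ with a two-phase point at $0$.

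If $\n u(0)\ne0$, the uniform $C^{1,1/2}$ bound and the implicit function theorem give the conclusion for $u_k$ in a fixed ball, with a fixed constant and with $g_+=g_-$. If $\n u(0)=0$, Proposition \ref{prop:flat} gives an $r<\rho/8$ and a rotation such that $\|(u_k)_{0,r}-U_\l\|_{C^1(B_4)}<\eta$ for large $k$. Proposition \ref{prop:epsreg} then gives the conclusion in a fixed ball with a fixed constant. Either way we have a contradiction for large $k$.
\end{proof}

\section{Optimality}\label{sec:sharp}

We first note that, near two-phase points, solutions and minimizers are the same thing.

\begin{lemma}\label{lem:min}
If $0$ is a two-phase point of a solution $u$ of \eqref{eq:log}, then $u$ minimizes $E$ on $B_s$ for all small $s$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:main}, in suitable coordinates there is a small cylinder about $0$ in which $|\n'u|\le\p_nu$ and $\p_nu>0$ on $\{u\ne0\}$. For some $t_1\in(0,\frac12)$, we have $u>2t_1$ on its top and $u<-2t_1$ on its bottom.

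For $|t|<2t_1$, let $p(x',t)$ be the value of $\n u$ at a point $(x',x_n)$ where $u=t$. If there is more than one such point, then $\n u=0$ at all of them. So $p$ is well defined and continuous, and it is smooth for $t\ne0$. Differentiating $\n u=p(x',u)$ gives $\dv_xp+p\cdot\p_tp=f(t)$ for $t\neq0$. Hence the field $(-p,\,F(t)-\frac12|p|^2)$ is divergence free in $(x,t)$, also across $t=0$ by continuity.

Let $s$ be so small that $|u|<t_1$ on $B_s$. Let $v-u\in H_0^1(B_s)$ with $|v|\le t_1$. The fluxes through the graphs of $v$ and $u$ agree, so
\[
E(v)\ge\int_{B_s}p(x',v)\cdot\n v-\tfrac12|p(x',v)|^2+F(v)=E(u).
\]
For a general competitor $v$, let $\bar v$ be its truncation at $\pm t_1$. The function $F$ increases with $|t|$ for $|t|\le1$ and grows subquadratically, so $F(v)\ge F(\bar v)-C|v-\bar v|^2$. For small $s$, Poincar\'e's inequality gives $E(v)\ge E(\bar v)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
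By Lemma \ref{lem:min}, it is enough to construct a solution in the plane and extend it trivially to $\R^n$. As in \cite{SUW2}, it will be odd in $x_2$. Let $t_0=e^{-1/\delta}$ and $f_\pm(t)=-\log\min(t,t_0)$, so that $f\in\F_\delta$.

\emph{Step 1: construction.} For small $d>0$, let $Q=(-1,1)\times(0,d)$. Minimize $\int_Q\frac12|\n u|^2+F(u)$ subject to $u=0$ on the bottom and $u=t_0\min(1,4x_1^+)$ on the top. By truncation, $0\le u\le t_0$. Monotone rearrangement in $x_1$ preserves these boundary values and $\int F(u)$, and it does not increase the Dirichlet integral \cite{BL}. So we may assume $\p_1u\ge0$.

Extend $u$ oddly in $x_2$. The $C^{1,\alpha}$ estimate of \cite{GG} needs only comparison with harmonic replacements, in balls which either miss the axis $\{x_2=0\}$ or are centered on it. These replacements are valid competitors. So $u$ is a solution of \eqref{eq:log} in $(-1,1)\times(-d,d)$.

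The subharmonic function $|u|$ vanishes on the horizontal sides for $x_1<0$. Hence $|u|\le Ce^{-c/d}$ on $B_d((-\frac12,0))$. As $m(d)\ge d^2$, Lemma \ref{lem:nondeg} gives $(-\frac12,0)\notin\supp u$ for small $d$.

Next, let $h$ be the harmonic replacement of $u$ in $Q$. Then $\int_Q|\n(u-h)|^2\le2\int_QF(h)\le Cd$. As $d\to0$, the function $h((\frac12,0)+dz)$ converges to $t_0z_2$. Therefore so does $u((\frac12,0)+dz)$, and by Lemma \ref{lem:compact} the convergence is in $C^1$ near $z=0$. So $(\frac12,0)\in\supp u$ for small $d$.

Fix $d$, and move the origin to the first point of $\supp u$ on the axis to the right of $(-\frac12,0)$. It is a two-phase point by oddness. It is a branch point because $u$ vanishes near the axis on its left.

By \eqref{eq:osc}, $\nu$ has a limit at $0$, and by symmetry this limit is $e_2$. Thus near $0$ we have $\{u>0\}=\{x_2>g(x_1)\}$, where $g\in C^1$, $g(0)=g'(0)=0$, and $g>0$ for $x_1<0$. Use polar coordinates $(\rho,\theta)$, and let $t=-\log\rho$. By \eqref{eq:osc}, and by Propositions \ref{prop:flat} and \ref{prop:adm} together with \eqref{eq:grad}, we have near $0$
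\begin{equation}\label{eq:exbounds}
|\nu_1|\le C/t,\qquad|u|\le C\rho^2t,\qquad|\n u|\le C\rho t .
\end{equation}

\emph{Step 2: lower bound.} The function $v=\p_1u\ge0$ solves $\Delta v=-v/u$ in $\{u>0\}$. Since $g$ is not constant, $v>0$ in this set near $0$. By \eqref{eq:exbounds} there is an $a>0$ such that
\[
Lv:=\Delta v+\frac{8a}{\rho^2t}\,v\le0\qquad\text{in }\{u>0\}\text{ near }0.
\]
For $0\le\theta\le\pi$ consider
\[
b=\rho\,(t^a\sin\theta-at^{a-1}\cos2\theta),\qquad\psi=\rho^{1/2}\cos\big(\tfrac34(\theta-\tfrac\pi2)\big)>0 .
\]
For small $\rho$,
\[
\rho\,Lb=at^{a-1}(6\sin\theta+3\cos2\theta)+O(t^{a-2})>0,\qquad\rho^2L\psi=\Big(\frac14-\frac9{16}+\frac{8a}t\Big)\psi<0,
\]
since $6\sin\theta+3\cos2\theta\ge3$.

Suppose that $g(x_1)=o(|x_1|/|\log|x_1||)$. On the set $G=\{b>0,\ \rho<\rho_0\}$ we have $\sin\theta\ge a/(2t)$. So $\overline G\setminus\{0\}\subset\{u>0\}$ if $\rho_0$ is small. Choose $K$ with $b\le Kv$ on $\overline G\cap\{\rho=\rho_0\}$. For $\mu>0$, the quotient $b/(v+\mu\psi)$ extends continuously by zero to the rest of $\p G$, including the origin. It has no positive interior maximum, because $Lb>0\ge L(v+\mu\psi)$. Letting $\mu\to0$ gives $b\le Kv$ in $G$.

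On the positive $x_2$-axis this reads $\p_1u\ge c\rho t^a$. By the last bound in \eqref{eq:exbounds}, $\nu_1\ge ct^{a-1}$ there. This contradicts the first bound in \eqref{eq:exbounds}, and the theorem follows.
\end{proof}

\end{document}
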